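# The Global Relative Langlands Duality for Even Orthosymplectic Pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the global geometric theta correspondence for $(\mathrm{SO}_{2m},\mathrm{Sp}_{2n})$ is Langlands–Arthur functoriality, for all $m,n\ge1$. We work with $\ell$-adic sheaves on a curve of genus at least two in large characteristic. Under the geometric Langlands equivalence, both theta lifting functors become the functors defined by the $L$-sheaf of Ben-Zvi, Sakellaridis and Venkatesh. The result holds on the whole automorphic categories, including their Eisenstein and non-tempered parts. It is the global counterpart, in all ranks, of the local duality proved by Mezer for $m=n$.

## 1. Introduction

### 1.1. The topic of this paper

Our main result, Theorem 1.1, identifies a geometric functor, the theta lifting, with an explicit spectral functor.

Let $C$ be a smooth projective connected curve of genus $g\ge2$ over $\overline{\mathbb F}_p$, and let $\mathsf e=\overline{\mathbb Q}_\ell$. We label our groups by their Langlands duals. For $a\ge2$ put $G_a=\mathrm{SO}_a$ if $a$ is even and $G_a=\mathrm{Sp}_{a-1}$ if $a$ is odd, so that $\check G_a=\mathrm{SO}_a$. Let $\mathrm{Bun}_a$ be the stack of $G_a$-bundles and $\mathrm{LS}_a$ the stack of $\mathrm{SO}_a$-local systems with restricted variation. The geometric Langlands equivalence reads
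$$\mathbb L:\ \mathcal D_a:=\mathrm{Shv}_{\rm Nilp}(\mathrm{Bun}_a)\xrightarrow{\ \sim\ }\mathcal S_a:=\mathrm{IndCoh}_{\rm Nilp}(\mathrm{LS}_a).$$

We describe the spectral functor first. Let $b=a+2k+1$ with $k\ge0$, and write the quadratic space $\mathsf e^b$ as
$$\langle v_1,\dots,v_k\rangle\oplus\langle v_0\rangle\oplus\mathsf e^a\oplus\langle v_k^*,\dots,v_1^*\rangle .$$
Here $v_0$ is a unit vector and the $v_i,v_i^*$ are hyperbolic pairs. Put $v_{k+1}^*=v_0$ and identify $\mathfrak{so}_b$ with $\Lambda^2\mathsf e^b$.

Let $T=\mathbb G_m^k$ be the torus rescaling the $v_i$, $i\ge 1$. Let $U$ be the unipotent radical of the stabilizer of the flag defined by $v_1,\dots,v_k$. For $1\le i\le k$, the coefficient of $v_i\wedge v_{i+1}^*$ is a character $\psi_i:\mathrm{SO}_a\ltimes U\to\mathbb G_a$. The projection $R\Gamma(C,\mathsf e)[1]\to H^2(C,\mathsf e)[-1]$ is a map $\mathrm{LS}_{\mathbb G_a}\to\mathbb A^1[-1]$. So we have maps
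$$\mathrm{LS}_a\times\mathrm{LS}_b\xleftarrow{\ (\pi_a,\pi_b)\ }\mathrm{LS}_{\mathrm{SO}_a\ltimes U}/T\xrightarrow{\ \psi\ }(\mathbb A^1[-1]/\mathbb G_m)^k .$$

Let $\delta$ be the skyscraper sheaf on $\mathbb A^1[-1]/\mathbb G_m$, and let $\langle1\rangle$ denote the twist by the standard character. There is a canonical map $\delta\to\delta\langle-1\rangle[2]$ whose fiber is $\mathcal O$. The *spectral exponential sheaf* is
$$\exp=\operatorname{colim}_j\,\delta\langle-j\rangle[2j],\qquad\text{so that}\qquad \exp\langle1\rangle\cong\exp[2].\tag{1.1}$$
Let $\Psi_{\rm Nilp}$ be the right adjoint to the inclusion $\mathrm{IndCoh}_{\rm Nilp}\subset\mathrm{IndCoh}$. Define
$$\Theta^{\rm spec}_{a\to b}(\mathcal F)=\Psi_{\rm Nilp}\,\pi_{b*}\big(\pi_a^!\mathcal F\overset!\otimes\psi^!\exp^{\boxtimes k}\big),$$
and define $\Theta^{\rm spec}_{b\to a}$ by exchanging $\pi_a$ and $\pi_b$. Both functors have as kernel the *$L$-sheaf*
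$$\mathcal L_{a,b}=\mathcal L_{b,a}=\Psi_{\rm Nilp}(\pi_a,\pi_b)_*\psi^!\exp^{\boxtimes k}.$$

We turn to the geometric functor. Since $a$ and $b$ have opposite parity, $(G_a,G_b)$ is a dual pair. Lysenko's theta sheaf restricts to a sheaf $\Theta$ on $\mathrm{Bun}_a\times\mathrm{Bun}_b$ (see §2.3). Put
$$\Theta_{a\to b}(\mathcal F)=\mathrm{pr}_{b!}(\mathrm{pr}_a^*\mathcal F\otimes\Theta),$$
and define $\Theta_{b\to a}$ symmetrically. These functors preserve nilpotent singular support.

**Theorem 1.1.** *Let $2\le a<b$ have opposite parity, and let $p$ be sufficiently large in terms of $a$ and $b$. Up to a cohomological shift, there are isomorphisms of functors*
$$\mathbb L\circ\Theta_{a\to b}\cong\Theta^{\rm spec}_{a\to b}\circ\mathbb L\quad\text{on }\mathcal D_a,\qquad\qquad\mathbb L\circ\Theta_{b\to a}\cong\Theta^{\rm spec}_{b\to a}\circ\mathbb L\quad\text{on }\mathcal D_b .$$

**Remark 1.2.** The only condition on $p$ is that the results recalled in Section 2 hold for the groups $G_c$ with $c\le a+b+2$. The shift is a single integer for each functor, and we do not compute it. Our isomorphisms are not canonical, and we make no claim about Frobenius.

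### 1.2. Relative Langlands duality

Ben-Zvi, Sakellaridis and Venkatesh [BZSV] attach a local and a global conjecture to a dual pair of hyperspherical varieties. Here the first variety is the tensor product of the standard representations of $G_a$ and $G_b$. Its expected dual is the twisted cotangent bundle of $\mathrm{SO}_b/(U,\psi)$, which is the equivariant Slodowy slice of Jordan type $(2k+1,1^a)$.

Mezer [Me] proved the local conjecture for $(\mathrm{SO}_{2n},\mathrm{Sp}_{2n})$ and deduced that the local theta correspondence realizes functoriality. Related local results are in [BFT], [BFKT] and [Fu]. Theorem 1.1 is the global conjecture, in the form that compares functors (cf. [BZSV, §12.3]), for every even orthosymplectic pair.

In [BZSV] the $L$-sheaf is defined using one cocharacter of $T$ and the single character $\sum\psi_i$. This gives the same object, since $\exp^{\boxtimes k}$ is the direct image, along $B\mathbb G_m\to BT$, of the pullback of $\exp$ by the sum map.

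The closest earlier work is due to Lysenko. He constructed the theta sheaf [Ly1], proved that theta lifting commutes with Hecke functors [Ly3], and proposed that it realizes geometric functoriality. With V. Lafforgue he proved that for $k=0$ it preserves the Whittaker normalization [LL]. We use both results. They concern Hecke operators and Whittaker coefficients, and the latter see only the image of a sheaf in $\mathrm{QCoh}$. For $k\ge1$ the image of $\mathcal L_{a,b}$ in $\mathrm{QCoh}$ is zero.

Other global cases of the duality are the Tate and Hecke periods [FW], and the Gross–Prasad period over an open part of the irreducible locus [CW]. The latter is the duality converse to our case $k=0$. Suzuki [Su] computed the image of the constant sheaf on $\mathrm{Bun}_G$, proving a conjecture of V. Lafforgue. For $G=\mathrm{SO}_{2m}$ this is the degenerate case $n=0$ of the theta correspondence. We do not use his result.

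### 1.3. Theta correspondence as Langlands functoriality

For $k=0$ the spectral functors are $\Psi_{\rm Nilp}\kappa_*$ and $\Psi_{\rm Nilp}\kappa^!$, where $\kappa:\mathrm{LS}_a\to\mathrm{LS}_{a+1}$ is the map $\sigma\mapsto\sigma\oplus\mathsf e$. Thus theta lifting is the functorial lift itself. For $k\ge1$, Theorem 1.1 says that it is the lift along $\mathrm{SO}_a\times\mathrm{SL}_2\to\mathrm{SO}_b$, with $\mathrm{SL}_2$ principal in $\mathrm{SO}_{2k+1}$. This is the geometric analogue of Adams' conjecture.

For a point $i_\sigma$ of $\mathrm{LS}_a$, let $\mathcal A_\sigma=\mathbb L^{-1}\Psi_{\rm Nilp}(i_{\sigma*}\mathsf e)$ be the Hecke eigensheaf with eigenvalue $\sigma$. If $a\geq3$ and $\sigma$ is irreducible, then $i_{\sigma*}\mathsf e$ is perfect. Theorem 1.1 therefore gives:

**Corollary 1.3.** *For $a\ge3$ and $\sigma$ irreducible, $\Theta_{a\to a+1}(\mathcal A_\sigma)\cong\mathcal A_{\sigma\oplus\mathsf e}$ up to a shift.*

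### 1.4. Outline of the proof

We first treat $\Theta_{a+1\to a}$ for large $a$. A rigidity argument shows that the results of [Ly3] and [LL] determine the image of its kernel in $\mathrm{QCoh}$. It needs no compatibility of Lysenko's Hecke isomorphisms with tensor products. We then prove a uniform lower bound for the cohomological degrees of all Hecke translates of $\Theta$. This bound implies that the kernel is determined by its image in $\mathrm{QCoh}$.

All other cases, and in particular all the non-tempered ones, are obtained by descending in rank. The constant term of $\Theta$ along an isotropic line of degree $d$ converges, as $d\to\infty$, to the theta sheaf of a smaller pair. This is a version of Rallis' tower property [Ra]. We prove that the $L$-sheaves have the same property, by carrying the root exchange of Ginzburg, Rallis and Soudry [GRS] over to the spectral side. The two limits then have to agree.

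### 1.5. Structure of this paper

Section 2 lists the results we quote. Section 3 proves the lower bound, and Section 4 treats the almost equal rank case. Sections 5 and 6 compute the limits of constant terms on the geometric and spectral sides. Section 7 concludes the proof. Appendix A contains two computations used in Section 6.

## 2. Notations and preliminaries

All categories are dg-categories, and $\mathrm{Hom}$ denotes the derived Hom. Shifts never depend on a connected component unless we say so. We fix a point $x\in C$ and a square root $\omega_C^{1/2}$.

### 2.1. Local systems

For an algebraic group $A$ over $\mathsf e$, let $\mathrm{LS}_A^{B}=(A^{2g}\times_A\mathrm{pt})/A$ be the Betti stack of a surface of genus $g$. After lifting $C$ to characteristic zero, $\mathrm{LS}_A$ becomes a disjoint union of formal completions of $\mathrm{LS}^B_A$, functorially in $A$ [AGKRRV1], [GR]. The completions are taken along fibers of the map to the coarse moduli space. We regard ind-coherent sheaves on $\mathrm{LS}_A$ as sheaves on $\mathrm{LS}_A^B$ supported on these fibers.

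We write $E_a$ for the tautological rank $a$ local system, and $V_x$ for the vector bundle attached to a representation $V$ and the point $x$. Up to isomorphism, $V_x$ does not depend on $x$.

For $a\ge5$, the stack $\mathrm{LS}^B_a$ is a classical local complete intersection, and its dualizing sheaf is a shift of $\mathcal O$. The locus where $E_a$ is not absolutely irreducible has codimension at least 2. For parabolic reductions this is in [GLC5]; reductions to $\mathrm S(\mathrm O_i\times \mathrm O_{a-i})$ have codimension $(2g-2)i(a-i)$ in the remaining smooth stack.

We use the theory of [AG]. Let $\Psi:\mathrm{IndCoh}_{\rm Nilp}\to\mathrm{QCoh}$ be the usual functor. The part of $\mathcal S_a$ over one connected component has a countable set of compact generators. The Serre pairing $\langle\mathcal F,\mathcal G\rangle=\Gamma(\mathcal F\otimes^!\mathcal G)$ makes $\mathcal S_a$ self-dual. So a continuous functor $\Phi:\mathcal S_a\to\mathcal S_b$ has a kernel $\mathcal K\in\mathcal S_a\otimes\mathcal S_b$, defined by $\langle\mathcal K,\mathcal F\boxtimes\mathcal G\rangle=\langle\Phi\mathcal F,\mathcal G\rangle$.

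### 2.2. The Langlands equivalence

The equivalence $\mathbb L$ is constructed in [GR] for a union of connected components of the stack of local systems. By [OAI], this union is the whole stack. We need the following properties.

**(L1)** $\mathbb L$ intertwines Hecke functors with tensoring by tautological local systems. A sheaf has nilpotent singular support if and only if all its Hecke transforms are lisse along $C$ [AGKRRV1]. Compact objects of $\mathcal D_a$ are compact in $\mathrm{Shv}(\mathrm{Bun}_a)$ [GR]. Thus they are built by finitely many cones and retracts from objects $f_!A$, where $f:S\to\mathrm{Bun}_a$ is a map from a scheme of finite type and $A$ is constructible.

**(L2)** The pairing $\mathrm{ev}(\mathcal F,\mathcal G)=R\Gamma_c(\mathrm{Bun}_a,\mathcal F\otimes\mathcal G)$ is perfect on $\mathcal D_a$. Beilinson's projector $\mathsf P$ satisfies $\mathrm{ev}(\mathsf P\mathcal F,\mathcal G)\cong\mathrm{ev}(\mathcal F,\mathcal G)$ for $\mathcal G\in\mathcal D_a$ [AGKRRV2]. If $\mathrm{Poinc}_a$ is the vacuum Poincaré sheaf, then $\mathbb L(\mathsf P\,\mathrm{Poinc}_a)$ is a shift of the dualizing sheaf $\omega_{\mathrm{LS}_a}$ [GR]. The same holds for $\mathbb G_m$.

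For $a\geq3$, let $P\subset G_a$ and $\check P\subset\mathrm{SO}_a$ be stabilizers of isotropic lines. Their Levi factors are $\mathbb G_m\times G_{a-2}$ and $\check M=\mathbb G_m\times\mathrm{SO}_{a-2}$, where $G_1$ is trivial. Let $\chi$ be the character of $\check P$ on its line, and also the corresponding line bundle at $x$. *Weights* always refer to the central $\mathbb G_m\subset\check M$. Both $\chi$ and the nilradical of $\check{\mathfrak p}$ have weight 1. Consider the maps
$$\mathrm{LS}_a\xleftarrow{\mathsf p}\mathrm{LS}_{\check P}\xrightarrow{\mathsf q}\mathrm{LS}_{\check M}.$$
Let $\mathrm{Eis}^d_!$ and $\mathrm{CT}^d_!$ be the Eisenstein and constant term functors for isotropic line subbundles of degree $d$.

**(L3)** There is an integer $d_0$ such that $\mathbb L$ intertwines $\mathrm{Eis}_!^d$ with $\mathsf p_*\mathsf q^*$ on objects of weight $d_0-d$. This holds up to a translation of $\mathrm{Pic}$ and a shift depending on $d$ [GLC3], [GR].

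The sign of $d$ in (L3) does not depend on conventions. Indeed, $\mathrm{Eis}^d_!$ has zero Whittaker coefficient for $d\gg0$, whereas $\Gamma\circ\mathsf p_*\mathsf q^*$ is non-zero on objects of arbitrarily large weight.

**(L4)** The right adjoint of $\mathrm{Eis}_!^d$ is $\mathrm{CT}_!^{-d}$, once the Levi factors of opposite parabolics are identified [DG].

### 2.3. The theta sheaf

Let $\mathcal M$ be a vector bundle on $C$ with an $\omega_C$-valued symplectic form. Lysenko's theta sheaf lives on the gerbe of square roots of $\det R\Gamma(\mathcal M)$. We shift it so that its stalk at $\mathcal M$ lies in degree $h^0(\mathcal M)$.

For an $\mathrm{SO}_{2m}$-bundle $V$ and an $\mathrm{Sp}_{2n}$-bundle $M$, take $\mathcal M=V\otimes M\otimes\omega_C^{1/2}$. Put $\lambda(A)=\det R\Gamma(A\otimes\omega_C^{1/2})$. The square root $\lambda(V)^n\otimes\lambda(M)^m$ defines the locally constructible sheaf $\Theta$. It does not depend on the orientation of $V$. We use four facts.

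**(Θ1)** Suppose that a family of bundles $\mathcal M$ has a Lagrangian subbundle $\mathcal I$, with extension class $\epsilon$. With respect to the square root $\det R\Gamma(\mathcal I)$, the theta sheaf is the $!$-direct image of the Artin–Schreier sheaf of the function $s\mapsto\langle\epsilon,s^2\rangle$ on $\mathrm{Hom}(\mathcal I,\omega_C)$, shifted by the Euler characteristic of $\mathcal I^*\otimes\omega_C$ [Ly1], [Ly2].

**(Θ2)** The theta sheaf of an orthogonal direct sum is the tensor product of the theta sheaves [Ly2].

**(Θ3)** Let $b=a+2k+1$ and $W\in\mathrm{Rep}(\mathrm{SO}_b)$. On $\mathrm{Bun}_a\times\mathrm{Bun}_b\times C$, the Hecke transform of $\Theta$ by $W$ is isomorphic to its Hecke transform by $W|_{\mathrm{SO}_a}$, up to the Chevalley involution. Here the restriction is cohomologically graded by the principal $\mathrm{SL}_2\subset\mathrm{SO}_{2k+1}$ [Ly3].

**(Θ4)** For $b=a+1$, we have $\Theta_{b\to a}(\mathrm{Poinc}_b)\cong\mathrm{Poinc}_a$ up to a shift [LL].

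Every irreducible representation of $\mathrm{SO}_a$ is a summand of a restriction from $\mathrm{SO}_b$. So (Θ3) and (L1) show that both theta functors preserve nilpotent singular support.

Let $\mathcal K_{a\to b}$ be the kernel of $\mathbb L\,\Theta_{a\to b}\,\mathbb L^{-1}$, with $a$ and $b$ in either order. Theorem 1.1 says that $\mathcal K_{a\to b}\cong\mathcal L_{a,b}$ up to a shift.

By (L1), $\Theta_{a\to b}$ sends compact objects to locally constructible ones, and $\mathrm{Hom}(\mathcal G,\Theta_{a\to b}\mathcal F)$ is finite dimensional for compact $\mathcal F$ and $\mathcal G$. Equivalently,
$$\langle\mathcal K_{a\to b},\mathcal H\rangle\ \text{ has finite dimensional total cohomology for every compact }\mathcal H.\tag{2.1}$$

## 3. A lower bound for Hecke translates

Let $\mathsf H_y$ be the Hecke functor of the standard representation at $y\in C$, acting on the factor $\mathrm{Bun}_{\mathrm{SO}_{2m}}$. The next statement globalizes a smallness argument that appears in the local theory [BFKT], [Me].

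**Proposition 3.1.** *Assume $2\le m\le n+1$, and let $x_1,\dots,x_r\in C$ be distinct. Then all stalks of $\mathsf H_{x_1}\cdots\mathsf H_{x_r}\Theta$ lie in degrees $\ge0$.*

*Proof.* Fix a point $(V,M)$ and put $D=\sum x_i$. Let $Q=\prod Q_i$, where $Q_i$ is the quadric of isotropic lines in $V_{x_i}$. A point $l\in Q$ defines a modification $V_l$ with $V(-D)\subset V_l\subset V(D)$. The stalk in question is $R\Gamma_c(Q,\Theta)[\dim Q]$.

By [DS], there is a Lagrangian subbundle $F\subset M$ so negative that $H^1(F^*\otimes V\otimes\omega_C^{1/2}(-D))=0$. The spaces $H^0(F^*\otimes V_l\otimes\omega_C^{1/2})$ then form a vector bundle $Z$ over $Q$. There is a proper map
$$\mu:Z\to\mathbb A:=H^0\big(F^*\otimes V\otimes\omega_C^{1/2}(D)\big).$$

Apply (Θ1) to $\mathcal I=V_l\otimes F\otimes\omega_C^{1/2}$. The stalk becomes $R\Gamma_c(Z,\mathcal E)[\dim Z]$ for a rank one local system $\mathcal E$ on $Z$. So it is the compactly supported cohomology of $\mu_*\mathcal E[\dim Z]$ on the affine space $\mathbb A$. If $\mu$ is semismall, this sheaf is perverse, and Artin vanishing gives the result.

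By the choice of $F$, the map $\mathbb A\to F^*\otimes\omega_C^{1/2}\otimes V(D)/V(-D)$ is surjective. Thus $\mu$ is a smooth base change of a product of $r$ maps, one for each $x_i$. Each of them has the form
$$Z_0=\{(l,s):l\in Q_i,\ s\in(V_l/V(-x_i))^{\oplus n}\}\longrightarrow(V(x_i)/V(-x_i))^{\oplus n},$$
where now $V_l$ is modified only at $x_i$.

We have $\dim Z_0=2m-2+2mn$. For $l\ne l'$, the space $(V_l\cap V_{l'})/V(-x_i)$ equals $l^\perp\cap l'^\perp$, and has dimension $2m-2$. So the part of the fiber square of $Z_0$ lying off the diagonal has dimension $2(2m-2)+n(2m-2)$. This is at most $\dim Z_0$ exactly when $m\le n+1$. Hence the map is semismall. ∎

## 4. The almost equal rank case

In this section $a\ge5$ and $b=a+1$. Put $\mathcal K=\mathcal K_{b\to a}$, and let $\Phi$ be the corresponding functor. Let $\gamma:\mathrm{LS}^B_a\to\mathrm{LS}^B_a\times\mathrm{LS}^B_b$ be the graph of $\kappa$.

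**Proposition 4.1.** *We have $\mathcal K\cong\mathcal L_{a,b}$ up to a shift.*

By (Θ3), there is an isomorphism of local systems on $C$ with coefficients in $\mathcal S_a\otimes\mathcal S_b$:
$$\nu:\ E_b\otimes\mathcal K\cong(E_a\oplus\mathsf e)\otimes\mathcal K.\tag{4.1}$$
For $\mathcal F\in\mathcal D_a$, (L2) and (Θ4) give, up to a shift,
$$\mathrm{ev}(\Theta_{b\to a}\mathsf P\,\mathrm{Poinc}_b,\mathcal F)\cong\mathrm{ev}(\mathrm{Poinc}_b,\Theta_{a\to b}\mathcal F)\cong\mathrm{ev}(\mathsf P\,\mathrm{Poinc}_a,\mathcal F).$$
As $\mathrm{ev}$ is perfect, we get, again up to a shift,
$$\Phi(\omega_{\mathrm{LS}_b})\cong\omega_{\mathrm{LS}_a}.\tag{4.2}$$

### 4.1. The tempered part

**Lemma 4.2.** *We have $\Psi\mathcal K\cong\Psi\mathcal L_{a,b}$ up to a shift.*

*Proof.* Fix a connected component of $\mathrm{LS}_a$. It corresponds to a maximal ideal $s$ of $R=\Gamma(\mathrm{LS}^B_a,\mathcal O)$. Let $\mathcal X$ be the base change of $\mathrm{LS}_a^B$ to the completed local ring $\widehat R_s$. Let $\mathcal F$ be the derived completion of $\Psi\mathcal K$ at $s$. Completion is an equivalence between objects supported over $s$ and complete objects. So it suffices to prove $\mathcal F\cong\gamma_*\mathcal O_{\mathcal X}$, after a shift independent of $s$.

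For $W\in\mathrm{Rep}(\mathrm{SO}_b)$ put $\mathcal F(W)=\mathrm{pr}_{a*}(W_x\otimes\mathcal F)$. These functors are t-exact and jointly conservative, because $\mathrm{LS}^B_b$ is the quotient of an affine scheme by $\mathrm{SO}_b$. They commute with completion. By (4.1) and (4.2), we may normalize the shift so that
$$\mathcal F\big((\mathsf e^b)^{\otimes r}\big)\cong(E_{a,x}\oplus\mathcal O_{\mathcal X})^{\otimes r}\qquad(r\ge0).$$
Hence $\mathcal F$ is a sheaf in degree zero on $\mathcal X\times\mathrm{LS}^B_b$, and every $\mathcal F(W)$ is a vector bundle on $\mathcal X$. The sheaf $\gamma_*\mathcal O_{\mathcal X}$ has the same two properties.

Let $\mathcal X^\circ\subset\mathcal X$ be the locus where $E_a$ is absolutely irreducible. The stack $\mathcal X$ is Cohen–Macaulay, and the complement of $\mathcal X^\circ$ has codimension at least 2. So both sheaves are the non-derived direct images of their restrictions over $\mathcal X^\circ$. It suffices to compare these restrictions.

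Let $\Gamma_g$ be the surface group. By Burnside's theorem, the map
$$\mathcal O_{\mathcal X^\circ}[\Gamma_g]\to\mathcal End(E_{a,x})\times\mathcal O_{\mathcal X^\circ}$$
is surjective. Let $\mathcal Y\subset\mathcal X^\circ\times\mathrm{LS}^B_b$ be the closed substack on which its kernel acts by zero on $E_{b,x}$. By (4.1), the kernel acts by zero on $E_{b,x}\otimes\mathcal F$. So $\mathcal F$ is an $\mathcal O_{\mathcal Y}$-module.

On $\mathcal Y$ we have $E_b=(E_a\otimes N_1)\oplus N_0$ for vector bundles $N_1,N_0$. Their ranks are either $(1,1)$ or $(0,a+1)$. Taking the $E_a$-isotypic part of $\nu$ gives
$$N_1\otimes\mathcal F\cong\mathcal F.\tag{4.3}$$
So $\mathcal F$ vanishes where $N_1=0$.

On the rest of $\mathcal Y$, the quadratic form of $E_b$ trivializes $N_1^{\otimes2}$ and $N_0^{\otimes 2}$, and the orientation identifies $N_0$ with $N_1^{\otimes a}$. This part of $\mathcal Y$ is therefore $\mathcal X^\circ\times B\mu_2$, with tautological line bundle $N_1$. The map $\gamma$ is the section on which $N_1$ is trivial, so $\gamma_*\mathcal O=\mathcal O\oplus N_1$.

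Write $\mathcal F=\mathcal F_0\oplus(\mathcal F_1\otimes N_1)$ with $\mathcal F_i$ on $\mathcal X^\circ$. Then $\mathcal F_0=\mathcal F(\mathsf e)\cong\mathcal O$, and $\mathcal F_1\cong\mathcal F_0$ by (4.3). Thus $\mathcal F\cong\gamma_*\mathcal O$ over $\mathcal X^\circ$. ∎

### 4.2. Recovering the non-tempered part

Put $\check G=\mathrm{SO}_a\times\mathrm{SO}_b$. Call $\mathcal N\in\mathcal S_a\otimes\mathcal S_b$ *bounded* if for every compact $\mathcal G$ there is an integer $c$ such that $\mathrm{Hom}(V_x\otimes\mathcal G,\mathcal N)$ lies in degrees $\ge-c$ for all $V\in\mathrm{Rep}(\check G)$.

**Lemma 4.3.** *If $\mathcal N$ is bounded, then $\mathcal N\cong\Psi^R\Psi\mathcal N$, where $\Psi^R$ is the right adjoint of $\Psi$.*

*Proof.* Let $\iota$ be the regular embedding of $\mathrm{LS}^B_{\check G}$ into the smooth stack $\check G^{2g}/\check G$. Its conormal bundle is $\check{\mathfrak g}^*_x$. For coherent $\mathcal G$, the complex $\iota^*\iota_*\mathcal G$ is perfect. It has a finite filtration with graded pieces $\Lambda^j\check{\mathfrak g}_x^*\otimes\mathcal G[j]$, and the counit is the projection onto the piece $j=0$.

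Let $\mathcal G$ be compact. Put $\mathcal G^{(0)}=\mathcal G$ and $\mathcal G^{(r+1)}=\mathrm{cone}(\iota^*\iota_*\mathcal G^{(r)}\to\mathcal G^{(r)})$. Then $\mathcal G^{(r)}$ is a finite extension of objects $V_x\otimes\mathcal G[i]$ with $i\ge2r$. The fiber $\mathcal G_r$ of $\mathcal G\to\mathcal G^{(r)}$ is perfect.

It follows that $\Psi\mathcal G=\operatorname{colim}\Psi\mathcal G_r$. Also $\mathrm{Hom}(\mathcal G^{(r)},\mathcal N)$ lies in degrees $\ge2r-c$, so its limit over $r$ vanishes. Therefore
$$\mathrm{Hom}(\mathcal G,\mathcal N)=\lim\mathrm{Hom}(\mathcal G_r,\mathcal N)=\lim\mathrm{Hom}(\Psi\mathcal G_r,\Psi\mathcal N)=\mathrm{Hom}(\Psi\mathcal G,\Psi\mathcal N).\qquad∎$$

*Proof of Proposition 4.1.* By Lemmas 4.2 and 4.3, it suffices to show that $\mathcal L_{a,b}$ and $\mathcal K$ are bounded. For compact $\mathcal G$ we have $\mathrm{Hom}(V_x\otimes\mathcal G,\mathcal L_{a,b})=\mathrm{Hom}(V_x\otimes\mathcal G,\gamma_*\omega)$. As $\gamma_*\omega$ is bounded below, $\mathcal L_{a,b}$ is bounded.

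For $\mathcal K$ it is enough to test on external products $\mathcal G$. Let $E$ be whichever of $E_a,E_b$ has even rank. By (4.1), each $V_x\otimes\mathcal K$ is a summand of a finite sum of objects $E_x^{\otimes r}\otimes\mathcal K$. We may replace $E_x^{\otimes r}$ by $E_{x_1}\otimes\dots\otimes E_{x_r}$ with distinct points $x_i$.

We must therefore bound from below, uniformly in $r$, the complexes
$$\mathrm{Hom}\big(\mathcal G_a,\ \mathrm{pr}_{a!}(\mathrm{pr}_b^*\mathcal F_b\otimes\mathsf H_{x_1}\cdots\mathsf H_{x_r}\Theta)\big),$$
for fixed compact $\mathcal G_a\in\mathcal D_a$ and $\mathcal F_b\in\mathcal D_b$. Here $m=n$ or $m=n+1$, so Proposition 3.1 applies. By (L1), we may replace $\mathcal F_b$ by an object $f_!A$. Direct image with compact support along a morphism of schemes is left t-exact. So the second argument of the Hom is bounded below uniformly in $r$. Since $\mathcal G_a$ is bounded above, we are done. ∎

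## 5. Constant terms of the theta kernel

In this section $a\ge4$ and $b\ge2$ have opposite parity, and either may be the larger. For a group with a given map to $\mathbb G_m$, let $\mathrm{LS}^0$ denote the preimage of the connected component of the trivial local system in $\mathrm{LS}_{\mathbb G_m}$. Let $\mathsf r:\mathrm{LS}^0_{\check P}\to\mathrm{LS}_{a-2}$ be the projection.

For $w\in\mathbb Z$ consider the functor
$$\mathsf E^w:\mathcal S_{a-2}\to\mathcal S_a,\qquad\mathsf E^w(\mathcal F)=\mathsf p_*(\chi^w\otimes\mathsf r^!\mathcal F).$$
The determinant of the relative tangent complex of $\mathsf q$ is a power of $\chi$. So, up to a shift,
$$\mathsf E^w(\mathcal F)=\mathsf p_*\mathsf q^*\big((\chi^{w+c}\otimes\omega_{\mathrm{LS}^0_{\mathbb G_m}})\boxtimes\mathcal F\big)\tag{5.1}$$
for a constant $c$. For $\mathcal N\in\mathcal S_a\otimes\mathcal S_b$ define $c^w\mathcal N\in\mathcal S_{a-2}\otimes\mathcal S_b$ by
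$$\langle c^w\mathcal N,\mathcal F\boxtimes\mathcal G\rangle=\langle\mathcal N,\mathsf E^w(\mathcal F)\boxtimes\mathcal G\rangle .$$

**Definition 5.1.** We write $\mathcal N\rightsquigarrow\mathcal N'$ if there are integers $s_w$ with the following property. For any finite collection of compact objects $\mathcal F_i\boxtimes\mathcal G_i$ and all $w\ll0$, the dg-functors $\langle c^w\mathcal N,-\rangle$ and $\langle\mathcal N'[s_w],-\rangle$ are isomorphic on the full subcategory formed by these objects.

**Lemma 5.2.** *Let $Y'\subset\mathrm{Bun}_{a-2}$ and $Y\subset\mathrm{Bun}_b$ be quasi-compact open substacks, and let $\Theta'$ be the theta sheaf of $(G_{a-2},G_b)$. For $d\gg0$, the restriction of $(\mathrm{CT}^d_!\otimes\mathrm{id})(\Theta)$ to $\mathrm{Pic}^d\times Y'\times Y$ is isomorphic to $\mathsf e\boxtimes\Theta'$, up to a shift depending only on $d$.*

*Proof.* For $d\gg0$, the map $\mathrm{Bun}_P\to\mathrm{Pic}\times\mathrm{Bun}_{a-2}$ is a neutral gerbe for a unipotent group over $\mathrm{Pic}^d\times Y'$. So the constant term is a shift of the restriction of $\Theta$ to the split bundles $L\oplus L^{-1}\oplus V'$.

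Let $V_b$ be the universal bundle on $Y$. By (Θ2), this restriction is the tensor product of $\Theta'$ with the theta sheaf of $(L\oplus L^{-1})\otimes V_b\otimes\omega_C^{1/2}$. Apply (Θ1) to $\mathcal I=L\otimes V_b\otimes\omega_C^{1/2}$. As $\mathrm{Hom}(\mathcal I,\omega_C)=0$ for $d\gg0$, the second factor is a shifted constant sheaf.

The square roots of determinants used here agree. Indeed, up to constant lines,
$$\lambda(L\oplus L^{-1})\cong\lambda(L)^2,\qquad\lambda(L\otimes V_b)\cong\lambda(L)^{\mathrm{rk}V_b}\otimes\lambda(V_b).$$
Moreover, invertible functions on these moduli stacks are locally constant. ∎

**Proposition 5.3.** *We have $\mathcal K_{a\to b}\rightsquigarrow\mathcal K_{a-2\to b}$ and $\mathcal K_{b\to a}\rightsquigarrow\mathcal K_{b\to a-2}$.*

*Proof.* By (L1), any finite collection of compact objects of $\mathcal D_{a-2}$ and $\mathcal D_b$ is $!$-extended from some $Y'$ and $Y$ as in Lemma 5.2. We use the Serre pairing in the form $\langle-,\mathbb D\mathcal G\rangle=\mathrm{Hom}(\mathcal G,-)$, for compact $\mathcal G$.

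Consider the first claim. By (5.1) and (L3), $\mathsf E^w$ corresponds to $\mathcal F\mapsto\mathrm{Eis}^d_!(\mathcal U\boxtimes\mathcal F)$, where $d=-w+\text{const}$. Here $\mathcal U$ is a sheaf on $\mathrm{Pic}^d$, and $R\Gamma_c(\mathrm{Pic}^d,\mathcal U)$ is one dimensional by (L2) for $\mathbb G_m$. By base change, the functor $\Theta_{a\to b}\circ\mathrm{Eis}^d_!$ is given by the kernel in Lemma 5.2. So for $w\ll0$, up to a shift,
$$\Theta_{a\to b}\,\mathrm{Eis}^d_!(\mathcal U\boxtimes\mathcal F)\big|_Y\cong\Theta_{a-2\to b}(\mathcal F)\big|_Y,$$
naturally in objects $\mathcal F$ extended from $Y'$.

Consider the second claim. The object $c^w\mathcal K_{b\to a}$ is the kernel of the following composition. Apply the theta functor and $\mathsf q_*\mathsf p^!$, then apply $\Gamma(\mathrm{LS}^0_{\mathbb G_m},\chi^w\otimes-)$ in the first variable, and project to $\mathcal S_{a-2}$.

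By (L3) and (L4), the part of $\mathsf q_*\mathsf p^!$ of weight $-w$ corresponds to $\mathrm{CT}^d_!$, again with $d=-w+\text{const}$. By Lemma 5.2, for $\mathcal G$ extended from $Y$ and $w\ll0$, we have up to a shift
$$\mathrm{CT}^d_!\,\Theta_{b\to a}(\mathcal G)\big|_{\mathrm{Pic}^d\times Y'}\cong\mathsf e\boxtimes\Theta_{b\to a-2}(\mathcal G)\big|_{Y'}.$$
The constant sheaf on $\mathrm{Pic}^d$ corresponds to a skyscraper of weight $-w$ at the trivial local system. The functor $\Gamma(\mathrm{LS}^0_{\mathbb G_m},\chi^w\otimes-)$ takes this skyscraper to a line. ∎

## 6. Constant terms of the $L$-sheaf

We keep the assumptions of Section 5. We freely use base change and the projection formula for ind-coherent sheaves.

**Lemma 6.1.** *For $c\ge3$ and $\mathcal G$ coherent on $\mathrm{LS}_c$, the weights of $\mathsf q_*\mathsf p^!\mathcal G\in\mathrm{IndCoh}(\mathrm{LS}_{\check M})$ are bounded above.*

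*Proof.* Write $\check G=\mathrm{SO}_c$. On framed Betti stacks, $\mathsf p$ factors as
$$\check P^{2g}\times_{\check P}\mathrm{pt}\longrightarrow Z':=\check P^{2g}\times_{\check G}\mathrm{pt}\longrightarrow\check G^{2g}\times_{\check G}\mathrm{pt}.$$
The second map is a base change of a regular embedding, so the $!$-pullback $\mathcal G'$ of $\mathcal G$ to $Z'$ is coherent. Functions on $\check P^{2g}$ have weights $\le0$. So the weights of $\mathcal G'$ are bounded above.

The first map is a base change of $\mathrm{pt}\to\mathrm{pt}\times_{\check G/\check P}\mathrm{pt}$. The $!$-pullback along it is computed by a Koszul complex $\mathcal G'\otimes\mathrm{Sym}(\check{\mathfrak g}/\check{\mathfrak p}[-2])$, and $\check{\mathfrak g}/\check{\mathfrak p}$ has weight $-1$. Finally, $\mathsf q_*$ takes cohomology of the unipotent radical, which does not raise weights.

All these objects are cohomologically bounded below. So a weight component vanishes as soon as its cohomology sheaves do. ∎

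Consequently, for fixed $\mathcal G$ there is a $w_0$ such that
$$\Gamma(\mathrm{LS}_{\check P},\ \mathsf p^!\mathcal G\overset!\otimes\mathsf q^!\mathcal H)=0\quad\text{for every }\mathcal H\in\mathrm{IndCoh}(\mathrm{LS}_{\check M})\text{ of weights}\le w_0.\tag{6.1}$$

### 6.1. Lowering the larger group

**Proposition 6.2.** *If $a=b+1$, then $\mathcal L_{a,b}\rightsquigarrow\mathcal L_{a-2,b}$.*

*Proof.* We have
$$\langle c^w\mathcal L_{a,b},\mathcal F\boxtimes\mathcal G\rangle=\Gamma\big(\mathcal Z,\ \chi^w\otimes(\mathcal F\boxtimes\mathcal G)|^!_{\mathcal Z}\big),\qquad\mathcal Z=\mathrm{LS}^0_{\check P}\times_{\mathrm{LS}_a}\mathrm{LS}_b .$$
The stack $\mathcal Z$ classifies $E_b$ together with a flat isotropic line $\chi\subset E_b\oplus\mathsf e$. The group $\mathrm{SO}_b$ has two orbits on isotropic lines, and they stratify $\mathcal Z$.

On the open stratum, $\chi$ projects isomorphically onto $\mathsf e$. The stratum is $\mathrm{LS}_{b-1}=\mathrm{LS}_{a-2}$, and it maps to $\mathrm{LS}_{a-2}\times\mathrm{LS}_b$ by the graph of $\kappa$. Its contribution is $\langle\mathcal L_{a-2,b},\mathcal F\boxtimes\mathcal G\rangle$.

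The closed stratum is $\mathrm{LS}^0_{\check P_b}$, where $\check P_b\subset\mathrm{SO}_b$ is the stabilizer of an isotropic line. Its normal complex is $R\Gamma(C,\chi^{-1})$. The dualizing sheaf of its formal neighbourhood has an increasing exhaustive filtration with graded pieces $\mathrm{Sym}^jR\Gamma(C,\chi^{-1})\otimes\omega$, $j\ge0$ [GRo, Ch. 9].

On the closed stratum, the pullback of $\mathcal F$ comes from the Levi factor and has weight zero. So the $j$-th piece contributes a complex as in (6.1), with $\mathcal H$ of weight $w-j$. For $w\ll0$ all these complexes vanish. ∎

### 6.2. Lowering the smaller group

**Proposition 6.3.** *If $a<b$, then $\mathcal L_{a,b}\rightsquigarrow\mathcal L_{a-2,b}$.*

*Proof.* Write $b=a+2k+1$ and $\mathsf e^a=\langle f\rangle\oplus\mathsf e^{a-2}\oplus\langle f^*\rangle$, where $\check P$ stabilizes $\langle f\rangle$. For a group $A\subset\mathrm{SO}_b$ equipped with maps to $\check M$ and with characters $\psi_1,\dots,\psi_k$, all compatible with $T$, put
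$$I(A,w)=\Gamma\Big(\mathrm{LS}^0_A/T,\ \chi^w\otimes\psi^!\exp^{\boxtimes k}\overset!\otimes(\mathcal F\boxtimes\mathcal G)|^!\Big).$$
This is a functor of $\mathcal F\in\mathcal S_{a-2}$ and $\mathcal G\in\mathcal S_b$. By base change,
$$\langle c^w\mathcal L_{a,b},\mathcal F\boxtimes\mathcal G\rangle=I(\check P\ltimes U,w).$$
The weights of the $\psi_i$ form a basis of $X^*(T)$. So by (1.1), a twist by a character of $T$ only shifts $I(A,w)$.

*Step 1: root exchange.* Let $\mathfrak u'$ be the part of $\mathfrak u$ that kills $f$ and $f^*$. Put
$$x_i=v_i\wedge f^*\quad(1\le i\le k),\qquad y_j=f\wedge v_j^*\quad(1\le j\le k+1),$$
$$\mathfrak c=\check{\mathfrak m}+\mathfrak u'+f\wedge\langle\mathsf e^{a-2},v_1,\dots,v_k\rangle .$$
Then $\mathfrak c$ is a subalgebra. The $x_i$ commute with each other, as do the $y_j$. We also have
$$[x_i,y_j]=\pm\,v_i\wedge v_j^*\ \ (i<j),\qquad[\mathfrak c,x_i]\subset\mathfrak c+\langle x_l\rangle_{l\le i},\qquad[\mathfrak c,y_j]\subset\mathfrak c+\langle y_l\rangle_{l\ge j}.$$
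In the last two relations, the terms $l=i$ and $l=j$ come only from the center of $\check{\mathfrak m}$.

Hence the following are Lie algebras of connected groups $A_r$ (for $0\le r\le k$) and $D_r$ (for $1\le r\le k$):
$$\mathfrak a_r=\mathfrak c+\langle x_i\rangle_{i\le r}+\langle y_j\rangle_{j\ge r+2},\qquad\mathfrak d_r=\mathfrak a_r+\mathfrak a_{r-1}.$$
We have $A_k=\check P\ltimes U$. Among the brackets in $\mathfrak d_r$ of the elements listed, only $[x_r,y_{r+1}]$ has a component on which some $\psi_i$ is non-zero, and there $i=r$. So every $\psi_i$ is a character of $A_r$, and for $i\ne r$ it is a character of $D_r$.

The character $\chi$, the coefficients of $x_r$ and $y_{r+1}$, and $\psi_r$ define a surjection $\mathfrak d_r\to\mathrm{Lie}(\mathbb G_m\ltimes\mathrm{Heis})$. Here $\mathrm{Heis}$ is the three dimensional Heisenberg group. The groups $A_r$ and $A_{r-1}$ are the preimages of the groups $B_x$ and $B_y$ of Lemma A.1.

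Every factor of the integrand other than $\psi_r^!\exp$ is pulled back from $\mathrm{LS}^0_{D_r}/T$. So Lemma A.1 and base change give $I(A_r,w)\cong I(A_{r-1},w+\text{const})$, up to a shift. Applying this $k$ times, we are reduced to studying $I(A_0,w)$ for $w\ll0$.

*Step 2: expansion along $y_1$.* Let $A$ be the connected group with Lie algebra $\mathfrak a_0+\langle y_1\rangle$. Then $A=\check M\ltimes U''$, where $U''$ is the unipotent group attached to the pair $(a-2,b)$ and the flag defined by $f,v_1,\dots,v_k$. Its $k+1$ characters are the coefficient of $y_1$ and $\psi_1,\dots,\psi_k$. Its torus is $\mathbb G_m\times T$.

The character $\chi$ and the coefficient of $y_1$ define a surjection $A\to\mathbb G_m\ltimes\mathbb G_a$, under which $A_0$ is the preimage of $\mathbb G_m$. Pull back the triangle of Lemma A.2 to $\mathrm{LS}^0_A/T$. This expresses $I(A_0,w)$ as an extension of two terms.

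The term coming from $\mathcal Q$ is the cohomology of
$$\mathrm{LS}_{\mathrm{SO}_{a-2}\ltimes U''}/(\mathbb G_m\times T)$$
with coefficients in the pullbacks of $\exp^{\boxtimes(k+1)}$ and $\mathcal F\boxtimes\mathcal G$, twisted by a character of $\mathbb G_m\times T$. By (1.1), it is a shift of $\langle\mathcal L_{a-2,b},\mathcal F\boxtimes\mathcal G\rangle$.

The term coming from $\mathcal R$ is built by colimits and shifts from the complexes $I(A,w+j)$, with $j$ bounded above. The group $A$ lies in the stabilizer $\check P_b\subset\mathrm{SO}_b$ of $\langle f\rangle$, and contains its unipotent radical. The maps to $\check M$ and the $\psi_i$ factor through the quotient of $A$ by this radical. So by base change, $I(A,w+j)$ has the form (6.1) for $\check P_b$, with $\mathcal H$ of weight $w+j$. For compact $\mathcal G$ and $w\ll0$, this term vanishes. ∎

## 7. Proof of Theorem 1.1

It remains to show that limits in the sense of Definition 5.1 are unique. We have not compared the isomorphisms for different $w$, so an argument is needed.

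**Lemma 7.1.** *Suppose that $\mathcal N\rightsquigarrow\mathcal K$ and $\mathcal N\rightsquigarrow\mathcal L$, and that $\mathcal K$ satisfies (2.1). Then $\mathcal K\cong\mathcal L$ up to a shift.*

*Proof.* For $w\ll0$, the functors $\langle\mathcal K,-\rangle$ and $\langle\mathcal L[s_w],-\rangle$ are isomorphic on any given finite collection of compact external products, for suitable integers $s_w$. If $\mathcal K=0$, this gives $\mathcal L=0$. Otherwise, evaluate on one such object whose pairing with $\mathcal K$ is non-zero. By (2.1), $s_w$ is eventually constant, and we may assume it is zero.

We can now work on one connected component. Choose compact generators $\mathcal H_1,\mathcal H_2,\dots$ that are external products. Let $\mathcal C_N$ be the full subcategory on the first $N$ of them, and let $\mathcal C=\bigcup\mathcal C_N$. View $\mathcal K$ and $\mathcal L$ as dg-modules $X$ and $Y$ over $\mathcal C$. Their values are finite dimensional, and their restrictions to each $\mathcal C_N$ are isomorphic.

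Put $W_N=H^0(Y^*\otimes_{\mathcal C_N}X)$ and $W=\operatorname{colim}W_N$. Since the values of $Y$ are finite dimensional,
$$H^0\mathrm{Hom}_{\mathcal C_N}(X,Y)=W_N^*,\qquad H^0\mathrm{Hom}_{\mathcal C}(X,Y)=W^*.$$

Let $J_i$ be the finite dimensional space of graded maps $H^\bullet X(\mathcal H_i)\to H^\bullet Y(\mathcal H_i)$. The evaluation maps $W_N^*\to J_i$ are dual to maps $J_i^*\to W_N$, whose kernels stabilize. So $W^*$ has the same image in $J_i$ as $W_N^*$ for $N\gg0$. This image contains an isomorphism. Therefore the determinant on $J_i$ pulls back to a non-zero polynomial $\Delta_i\in\mathrm{Sym}(W)$.

The countably many $\Delta_i$ involve countably many basis vectors of $W$, and their coefficients generate a countable field. The field $\mathsf e$ has infinite transcendence degree over it. Assigning algebraically independent values to these basis vectors gives a point of $W^*$ at which no $\Delta_i$ vanishes. This point is an isomorphism $X\to Y$. ∎

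*Proof of Theorem 1.1.* Say that an ordered pair $(c,c')$ of integers of opposite parity is *good* if $\mathcal K_{c\to c'}\cong\mathcal L_{c,c'}$ up to a shift. By Propositions 5.3, 6.2 and 6.3 and Lemma 7.1, a good pair remains good under the following operations:

1. if $|c-c'|=1$ and the larger entry is at least 4, subtract 2 from the larger entry;
2. if the smaller entry is at least 4, subtract 2 from the smaller entry.

By Proposition 4.1, the pair $(c+1,c)$ is good for $c\ge5$. Repeating operation 1 shows that $(c+1,c)$ and $(c,c+1)$ are good for all $c\ge2$. In particular $(b-1,b)$ and $(b,b-1)$ are good. Applying operation 2 to them $k$ times shows that $(a,b)$ and $(b,a)$ are good. ∎

## Appendix A. Two computations with the exponential sheaf

Let $D$ be one of the following two groups:

- $\mathbb G_m\ltimes\mathbb G_a$, whose Lie algebra has basis $h,y$ with $[h,y]=y$;
- $\mathbb G_m\ltimes\mathrm{Heis}$, whose Lie algebra has basis $h,x,y,z$, where $x,y,z$ have weights $-1,1,0$ and $[x,y]=z$.

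A torus $T$ acts on $D$ by rescaling the basis, and everything below is $T$-equivariant. The sign $\approx$ denotes an isomorphism up to a shift and a twist by a character of $\mathbb G_m\times T$.

Put $H=H^1(C,\mathsf e)$, with its intersection pairing. By formality [GM], $\mathrm{LS}^0_D$ is the quotient by $D$ of the derived zero locus of
$$\mu:H\otimes\mathfrak d\to\mathfrak d,\qquad\mu(\alpha)=\tfrac12[\alpha,\alpha],$$
completed along $\tau=0$. Here $\tau,\xi,\eta\in H$ denote the components of $\alpha$ along $h,x,y$. This description is functorial in the group.

We recall Koszul duality [Is], [To]. Let $Y$ be a smooth affine $D$-variety, and let $\mu:Y\to N$ be an equivariant map to a representation. Then $\mathrm{IndCoh}(\mu^{-1}(0)/D)$ is the category of graded matrix factorizations of $\phi(\mu(\alpha))$ on $(Y\times N^*)/D$, where $\phi\in N^*$. Up to $\approx$, this equivalence has the following properties.

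- The dualizing sheaf corresponds to the structure sheaf of $\{\phi=0\}$.
- Let $\psi\in N^*$ be a non-zero semi-invariant with $\psi\circ\mu=0$. Then $\psi^!\exp$ corresponds to the structure sheaf of $\{\phi\in\mathbb G_m\cdot\psi\}$.
- Direct image along an inclusion $(Y',N',D')\subset(Y,N,D)$ corresponds to pull-push through $(Y'\times N^*)/D'$.

We also use Knörrer periodicity. For the potential $t\langle\xi,\eta\rangle$ with $t$ invertible, we have $\mathcal O_{\xi=0}\approx\mathcal O_{\eta=0}$, because one Koszul factorization resolves both.

**Lemma A.1.** *Let $D=\mathbb G_m\ltimes\mathrm{Heis}$. Let $B_x$ and $B_y$ be the subgroups with Lie algebras $\langle h,x,z\rangle$ and $\langle h,y,z\rangle$, and let $\psi$ be the coefficient of $z$. The direct images of $\psi^!\exp$ from $\mathrm{LS}^0_{B_x}$ and from $\mathrm{LS}^0_{B_y}$ to $\mathrm{LS}^0_D$ are isomorphic up to $\approx$.*

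*Proof.* The first object corresponds to the direct image of the structure sheaf of
$$\{\eta=0,\ \phi_h=\phi_x=0,\ \phi_z\ne0\}/B_x,$$
and the second is described symmetrically. Both are direct images from the open set $\{\phi_z\ne0\}$.

On this open set, the quotient of $\mathrm{Heis}$ by its center acts simply transitively on the values of $(\phi_x,\phi_y)$. So we may pass to the slice $\phi_x=\phi_y=0$, where the potential is $\phi_z\langle\xi,\eta\rangle$. On the first locus, the one-parameter subgroup of $x$ acts simply transitively on the values of $\phi_y$, and symmetrically on the second.

The two objects thus become the structure sheaves of $\{\eta=0,\ \phi_h=0\}$ and $\{\xi=0,\ \phi_h=0\}$ in the slice. The potential does not involve $\phi_h$, so Knörrer periodicity applies. ∎

**Lemma A.2.** *Let $D=\mathbb G_m\ltimes\mathbb G_a$. Consider the maps $i:\mathrm{LS}^0_{\mathbb G_m}\to\mathrm{LS}^0_D$ and $u:\mathrm{LS}_{\mathbb G_a}/\mathbb G_m\to\mathrm{LS}^0_D$, and let $\psi$ be the coefficient of $y$. There is an exact triangle*
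$$\mathcal R\to i_*\omega\to\mathcal Q,\qquad\mathcal Q\approx u_*\psi^!\exp .$$
*Here $\mathcal R$ is built by colimits, shifts and twists by characters of $T$ from the objects $\chi^j\otimes\omega_{\mathrm{LS}^0_D}$, with $j$ bounded above.*

*Proof.* Factor $i$ as
$$\mathrm{LS}^0_{\mathbb G_m}\to\mathcal B:=\{\eta=0\}/\mathbb G_m\xrightarrow{\ i'\ }\mathrm{LS}^0_D .$$
The stack $\mathcal B$ is the bundle over $\mathrm{LS}^0_{\mathbb G_m}$ with fiber $\mathbb A^1[-1]$ of weight 1, and the first map is its zero section. So the direct image of $\omega$ to $\mathcal B$ is the pullback of $\delta$, up to $\approx$. Let $\mathcal Q$ and $\mathcal R$ be the images under $i'_*$ of the pullbacks of $\exp$ and of the fiber of $\delta\to\exp$, respectively.

That fiber has an increasing exhaustive filtration with graded pieces $\mathcal O\langle-j\rangle[2j]$, $j\ge0$. The map $i'$ is the composition of the regular embedding $\{\eta=0\}$ with a $\mathbb G_a$-torsor. The Koszul resolution of the embedding involves finitely many weights. The functions on $\mathbb G_a$ are filtered with graded pieces of weights $\le0$. This proves the claim about $\mathcal R$.

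Under Koszul duality the potential is $\phi_y\langle\tau,\eta\rangle$. The objects $\mathcal Q$ and $u_*\psi^!\exp$ correspond to the direct images of the structure sheaves of
$$\{\eta=0,\ \phi_h=0,\ \phi_y\ne0\}/\mathbb G_m\qquad\text{and}\qquad\{\tau=0,\ \phi_y\ne0\}/D .$$
Where $\phi_y\ne0$, the group $\mathbb G_a$ acts simply transitively on the values of $\phi_h$. On the slice $\phi_h=0$, the two objects are $\mathcal O_{\eta=0}$ and $\mathcal O_{\tau=0}$. Knörrer periodicity concludes the proof. ∎
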